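\documentclass[11pt, a4paper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremIntro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definitionIntro}[theoremIntro]{Definition}

\newcommand\al{\alpha}
\newcommand\bt{\beta}
\newcommand\gm{\gamma}
\newcommand\dl{\delta}
\newcommand\lm{\lambda}
\newcommand\sg{\sigma}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\lla{\langle\!\langle}
\newcommand\rra{\rangle\!\rangle}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\tr{\mathrm{tr}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\B}{\mathrm{B}}
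\newcommand{\C}{\mathrm{C}}
\newcommand{\1}{\mathbf{1}}
\setlist[enumerate,1]{label={\upshape (\arabic*)}}

\title{Twelve axes determine the Griess algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise the Griess algebra by a $12\times 12$ Gram matrix. Suppose that a real axial algebra of Monster type $(\frac14,\frac1{32})$ with a positive definite Frobenius form is generated by twelve axes labelled by the tree $Y_{443}$, with inner product $\frac{13}{256}$ for adjacent nodes and $\frac18$ for non-adjacent ones. We prove that it is the Griess algebra. Nothing is assumed about its dimension or its group. The main step is to show that positivity forces the spider relation in the presentation of the Monster. We also determine which $Y$-shaped diagrams containing $E_6$ occur, and show that the twelve axes cannot occur in Monster type $(\al,\bt)$ with $\al\geq\frac14$ unless $(\al,\bt)=(\frac14,\frac1{32})$.
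\end{abstract}

\section{Introduction}

Ivanov's Majorana algebras \cite{book}, and after them the axial algebras of Monster type \cite{HRS1}, were designed as an axiomatic setting for the Griess algebra $V$. This is the real algebra of dimension $196884$ whose automorphism group is the Monster $M$ \cite{Griess, Conway, Tits}. The symmetric $2$-generated algebras of Monster type are now classified (see \cite{yabe, guide}). With more generators, one normally starts from a finite group acting on a prospective set of axes and asks which algebras it supports, as in \cite{IPSS, A12}. This leaves a basic question unanswered. What singles out $V$ within its class, if the Monster is not supplied in advance?

The split spin factor algebras of M\textsuperscript{c}Inroy and Shpectorov \cite{splitspin} suggest the form that an answer could take. There the input is a bilinear form, and the group and the set of axes are read off afterwards. We show that the Griess algebra, too, is determined by the inner products of a few axes.

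Let $Y_{pqr}$ be the tree with a central node $a$ and three arms of $p$, $q$ and $r$ further nodes. Going outwards, the nodes on arm $i$ are called $b_i,c_i,d_i,\dots$. For example, $Y_{443}$ is
\[
\setlength{\arraycolsep}{2pt}
\begin{array}{ccccccccccccccccc}
e_1&-&d_1&-&c_1&-&b_1&-&a&-&b_2&-&c_2&-&d_2&-&e_2\\
&&&&&&&&|\\
&&&&&&&&b_3&-&c_3&-&d_3
\end{array}
\]
We call a real commutative algebra \emph{Euclidean} if it is equipped with a positive definite Frobenius form. All our axes are primitive and have length $1$.

\begin{theoremIntro}\label{main}
Let $A$ be a Euclidean algebra generated by twelve axes $x_v$, $v\in Y_{443}$, of Monster type $(\frac14,\frac1{32})$. Suppose that, for $u\neq v$,
\begin{equation}\label{gram}
(x_u,x_v)=\begin{cases}\frac{13}{256}&\text{if $u$ and $v$ are adjacent,}\\[2pt] \frac18&\text{otherwise.}\end{cases}
\end{equation}
Then $A$ is isomorphic to the Griess algebra. Conversely, the Griess algebra contains such $12$-tuples of axes, and the Monster permutes them regularly.
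\end{theoremIntro}

We do not assume that $A$ is finite dimensional, or that its Miyamoto group is finite. Nor do we use the Norton inequality or the $2\A$-axiom of Majorana theory.

The two numbers in (\ref{gram}) just encode Coxeter relations between the axes. In that form, the hypothesis makes sense for every Monster type.

\begin{definitionIntro}
Let $\Gamma$ be a tree. A \emph{$\Gamma$-system of type $(\al,\bt)$} is a family of distinct axes $x_v$, $v\in\Gamma$, of Monster type $(\al,\bt)$ in a Euclidean algebra, with Miyamoto involutions $\tau_v$, such that for $u\neq v$
\begin{enumerate}
\item $x_u^{\tau_v}=x_v^{\tau_u}$ if $u$ and $v$ are adjacent;
\item $x_u^{\tau_v}=x_u$ and $(x_u,x_v)\neq0$ otherwise.
\end{enumerate}
\end{definitionIntro}

Among the trees $Y_{pqr}$ containing $E_6=Y_{221}$, positivity of the Cartan matrix selects the subdiagrams of $E_8=Y_{421}$. For axes there is a parallel statement, with the Monster in place of the Weyl group of $E_8$.

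\begin{theoremIntro}\label{diagrams}
Let $p\geq q\geq r\geq1$ and $q\geq2$. A $Y_{pqr}$-system of type $(\frac14,\frac1{32})$ exists if and only if $Y_{pqr}$ is a subdiagram of $Y_{553}$. All these diagrams occur in $V$. If $Y_{pqr}$ contains $Y_{443}$, then every such system generates a copy of $V$.
\end{theoremIntro}

The same configuration distinguishes the fusion law of $V$ within the two-parameter family.

\begin{theoremIntro}\label{parameters}
If there is a $Y_{443}$-system of type $(\al,\bt)$, then $\al\leq\frac14$. If $\al=\frac14$, then $\bt=\frac1{32}$ and the system generates the Griess algebra.
\end{theoremIntro}

The $Y$-diagrams come from the work of Conway, Norton and Soicher \cite{CNS}. By a deep theorem of Ivanov and Norton \cite{IvanovGeom, Norton, IvanovY}, the Coxeter group of $Y_{443}$ becomes $2\times M$ once we impose the \emph{spider relation}
\[
(ab_1c_1ab_2c_2ab_3c_3)^{10}=1.
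\]
We use this theorem and do not give a new proof of it. Our main point is that for axes the spider relation need not be imposed: it follows from the Coxeter relations. We attach an axis to each root of the infinite root system of the diagram. Positivity then restricts the translations of the affine subdiagrams so tightly that only the spider relation is left. This fails for the smaller diagrams $Y_{442}$ and $Y_{433}$.

Several earlier ideas enter the proof or lie close to it. Our coordinates are those of Conway and Pritchard \cite{CP}, and relations which kill translations of affine subdiagrams are the theme of Conway and Simons \cite{CS}. Franchi, Ivanov and Mainardis used positivity of Gram matrices to restrict Majorana representations of symmetric groups \cite{FIM}. The doubling of axes in Lemma \ref{double} is due to M\textsuperscript{c}Inroy and Shpectorov \cite{forbidden}. In vertex operator algebras, Miyamoto \cite{Miy} realised related diagrams on the Moonshine module, and Lam and Yamauchi \cite{LY} connected configurations of $2\A$ and $3\A$ pairs with the Fischer groups.

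\section{Axial algebras}

Throughout, $A$ is a Euclidean algebra, possibly of infinite dimension. So its inner product satisfies $(xy,z)=(x,yz)$. We fix distinct $\al,\bt\in\RR\setminus\{0,1\}$ and write $A_\lm(x)$ for the $\lm$-eigenspace of multiplication by $x$.

\begin{table}[ht]
\[
\begin{array}{|c||ccc|c|}
\hline
\ast&1&0&\al&\bt\\
\hline\hline
1&1&&\al&\bt\\
0&&0&\al&\bt\\
\al&\al&\al&1,0&\bt\\
\hline
\bt&\bt&\bt&\bt&1,0,\al\\
\hline
\end{array}
\]
\caption{The Monster type fusion law}\label{fusion}
\end{table}

\begin{definition}
An \emph{axis} of Monster type $(\al,\bt)$ is an idempotent $x$ with $(x,x)=1$ and $A_1(x)=\RR x$, such that $A$ is the sum of the $A_\lm(x)$, $\lm\in\{1,0,\al,\bt\}$, and $A_\lm(x)A_\mu(x)\subseteq\sum_{\nu\in\lm\ast\mu}A_\nu(x)$, where $\ast$ is given in Table \ref{fusion}.
\end{definition}

The \emph{Miyamoto involution} $\tau_x$ is the automorphism which negates $A_\bt(x)$ and fixes the sum $A_+(x)$ of the other three eigenspaces. The subalgebra $A_+(x)$ has an automorphism $\sg_x$, which negates $A_\al(x)$ and fixes $A_1(x)\oplus A_0(x)$. Both maps are isometries, as the eigenspaces are orthogonal.

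Two axes $x_0$ and $x_1$ extend to a sequence $x_k$, $k\in\ZZ$, in which $\tau_{x_j}$ sends $x_k$ to $x_{2j-k}$. The set of all $x_k$ is their \emph{axet}. The subalgebra $\lla x_0,x_1\rra$ that they generate is \emph{symmetric} if it has an automorphism interchanging them. We write $[x,y]:=256(x,y)$.

\begin{theorem}[Norton--Sakuma; see \cite{Sakuma, IPSS, HRS1}]\label{NS}
In type $(\frac14,\frac1{32})$, the algebra $\lla x_0,x_1\rra$, with its generators and its form, has one of the nine isomorphism types $n\mathrm{X}$ in Table $\ref{NStable}$. The axet has size $n$, and $x_{k+n}=x_k$.
\end{theorem}

\begin{table}[ht]
\[
\begin{array}{|c|l|c|}
\hline
\text{Type}&[x_0,x_k],\ 0\leq k<n&\text{Mean}\\
\hline\hline
1\A&256&256\\
2\A&256,32&144\\
2\B&256,0&128\\
3\A&256,13,13&94\\
3\C&256,4,4&88\\
4\A&256,8,0,8&68\\
4\B&256,4,32,4&74\\
5\A&256,6,6,6,6&56\\
6\A&256,5,13,32,13,5&54\\
\hline
\end{array}
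\]
\caption{Inner products in the Norton--Sakuma algebras}\label{NStable}
\end{table}

We call $n\mathrm{X}$ the \emph{type} of the pair $x_0,x_1$. Since $\tau_{x_n}=\tau_{x_0}$, we have $(\tau_{x_0}\tau_{x_1})^n=1$ on the whole of $A$.

Let us return to arbitrary $(\al,\bt)$. We say that axes $x$ and $z$ \emph{commute} if each is fixed by the Miyamoto involution of the other. Then $\tau_x$ commutes with $\sg_z$ on $A_+(z)$. So $x^{\sg_z}$ is an axis of $A_+(z)$ and it has the same Miyamoto involution there as $x$. Also, $\lla x,z\rra$ is of Jordan type $\al$. If $\al\neq\frac12$, it follows from \cite[Theorem 1.1]{HRS2} that $(x,z)\in\{0,\frac\al2,1\}$. In the middle case,
\begin{equation}\label{3C}
(x,x^{\sg_z})=\tfrac\al2\qquad\text{and}\qquad x\,x^{\sg_z}=\tfrac\al2(x+x^{\sg_z}-z).
\end{equation}

\begin{lemma}\label{double}
Let $x$ and $y$ be axes whose axet $X$ has odd size $n>1$. Suppose that an axis $z$ commutes with both, and $(x,z)\neq0$. Set $\sg=\sg_z$. Then $\lla x^\sg,y\rra$ is symmetric and its axet $X\cup X^\sg$ has size $2n$. In type $(\frac14,\frac1{32})$, this forces $n=3$, $[x,y]=13$ and $[x^\sg,y]=5$.
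\end{lemma}

\begin{proof}
As $\tau_y$ moves $x$, we have $x\neq z$ and so $\lm:=(x,z)\neq0,1$. If $x^\sg=x$, then $zx=\lm z$ and $\lm=(zx,x)=\lm^2$, a contradiction. On $A_+(z)$, both pairs give the same dihedral group $D=\la\tau_x,\tau_y\ra$, and $X$ and $X^\sg$ are $D$-orbits. They are different, because $\tau_x$ fixes $x^\sg$, whereas $x$ is its only fixed point in $X$. Multiplying $\sg$ by a reflection in $D$ which interchanges $x$ and $y$ gives the required symmetry. The last claim can be read from Table \ref{NStable}.
\end{proof}

Positivity will mostly be used in the following form.

\begin{lemma}\label{positive}
Let $\Delta$ be a regular graph of valency $k$ on $N$ vertices and let $\theta\neq k$ be an eigenvalue of $\Delta$. Suppose that vectors indexed by the vertices have inner product $g_0$, $g_1$ or $g_2$, according as the vertices are equal, adjacent or non-adjacent. Then
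\[
g_0+\theta g_1-(\theta+1)g_2\geq0\qquad\text{and}\qquad g_0+kg_1+(N-k-1)g_2\geq0.
\]
\end{lemma}

\begin{proof}
Both numbers are eigenvalues of the Gram matrix.
\end{proof}

The graph of a finite root system has the pairs $\pm u$ of roots as vertices, adjacent when not orthogonal. We need four well-known strongly regular graphs \cite{BvM}.
\[
\begin{array}{|c||c|c|c|c|}
\hline
\text{Graph}&A_5&E_6&E_8&\text{Schl\"afli}\\
\hline
\text{Parameters}&(15,8,4,4)&(36,20,10,12)&(120,56,28,24)&(27,16,10,8)\\
\theta&2,-2&2,-4&8,-4&4,-2\\
\hline
\end{array}
\]

\section{Roots and axes}

\emph{From now on, $\Gamma=Y_{pqr}$ with $p\geq q\geq r\geq1$ and $q\geq2$.} Let $L$ be its root lattice. This has the nodes as a basis, with $v\cdot v=2$, and with $u\cdot v=-1$ or $0$ for adjacent or non-adjacent nodes. The Coxeter group $W$ acts on $L$ on the right. By a \emph{root} we mean an image of a node under $W$, and $s_u$ is the reflection in the root $u$. We refer to \cite{Bourbaki, Kac} for standard facts about these objects.

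Let $(x_v)$ be a $\Gamma$-system of any type. Since $\tau_{x^g}=\tau_x^g$ for every automorphism $g$, the $\tau_v$ satisfy the Coxeter relations. Hence $W$ acts on $A$, with $s_v$ acting as $\tau_v$.

\begin{proposition}
The system extends uniquely to a family of axes $x_u$, indexed by all roots, such that $x_{-u}=x_u$ and $x_u^w=x_{u^w}$ for $w\in W$. The reflection $s_u$ acts as $\tau_{x_u}$.
\end{proposition}

\begin{proof}
We must show that $x_v^w=x_{v'}$ whenever $v$ and $v'$ are nodes with $v^w=\pm v'$. Replacing $w$ by $s_vw$ if necessary, we may assume that $v^w=v'$. We use induction on the length of $w$.

If $w\neq1$, choose a node $u$ such that $u^w$ is negative; note that $u\neq v$. Write $w=w_1w_2$, where $w_1\in\la s_u,s_v\ra$ and $w_2$ is shortest in the coset $\la s_u,s_v\ra w$. Then $w_2$ is shorter than $w$, and $u^{w_2}$ and $v^{w_2}$ are positive. Now $v^{w_1}$ is an integral combination of $u$ and $v$ with coefficients of one sign, and its image under $w_2$ has height $1$. Hence $v^{w_1}\in\{u,v\}$.

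So either $u$ and $v$ are non-adjacent and $w_1=s_u$, or they are adjacent and $w_1=s_us_v$. In both cases $x_v^{w_1}=x_{v^{w_1}}$ by the definition of a system, and induction applies to $w_2$.
\end{proof}

\begin{lemma}\label{pairs}
Up to signs, $W$ is transitive on the pairs of roots with $u\cdot v=0$, and on those with $u\cdot v=\pm1$.
\end{lemma}

\begin{proof}
The group $\la s_u,s_v\ra$ is finite, so it is conjugate into a finite standard parabolic subgroup. In the corresponding root system, the roots lying in the plane of $u$ and $v$ have a base $u,\pm v$. This extends to a base of the whole system \cite[VI.1.7]{Bourbaki}. So our pair is conjugate, up to signs, to a pair of nodes.

Any two nodes lie on one of the three paths formed by $a$ and two arms. On each path the claim is clear, since the group is symmetric. Finally, the path with arms $1$ and $2$ shares with each of the other two paths an adjacent pair $a,b_i$ and a non-adjacent pair $a,c_i$.
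\end{proof}

\begin{corollary}\label{values}
Axes of type $(\frac14,\frac1{32})$ form a $\Gamma$-system if and only if they satisfy \textup{(\ref{gram})}. In that case, for all roots $u$ and $v$, we have $[x_u,x_v]=32$ if $u\cdot v=0$, and $[x_u,x_v]=13$ if $u\cdot v=\pm1$.
\end{corollary}

\begin{proof}
By Theorem \ref{NS}, (\ref{gram}) says that adjacent pairs have type $3\A$ and non-adjacent pairs have type $2\A$, and this gives a system. Conversely, non-adjacent pairs in a system have type $2\A$. Lemma \ref{double}, with $z=x_{c_2}$, shows that $[x_a,x_{b_1}]=13$. Now apply Lemma \ref{pairs}.
\end{proof}

For calculations, we identify $L$ with the lattice of integer vectors $(\xi_1;\xi_2;\xi_3)$, whose three rows have lengths $p+1$, $q+1$ and $r+1$ and a common sum $h$. The norm is $\xi_1^2+\xi_2^2+\xi_3^2-h^2$. Each row of $a$ is $(1,0,\dots,0)$. The $j$th node on arm $i$ has entries $-1,1$ in positions $j,j+1$ of row $i$ and zeros elsewhere. Thus $W$ contains all permutations within each row. We omit commas and write $\bar1$ for $-1$.

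\section{Affine diagrams}

In this and the next two sections, the type is $(\frac14,\frac1{32})$.

Suppose that $\Gamma$ contains one of the affine diagrams $Y_{222}=\tilde E_6$ or $Y_{521}=\tilde E_8$. Let $\dl$ be its null vector and let $\Phi$ be the finite root system of $Y_{221}$ or $Y_{421}$, respectively. The roots of the affine diagram are the $u+k\dl$, with $u\in\Phi$ and $k\in\ZZ$.

For fixed $u$, the axes $x_{u+k\dl}$ form the sequence generated by $x_u$ and $x_{u+\dl}$. The type of this pair does not depend on $u$, as $W(\Phi)$ is transitive on $\Phi$ and fixes $\dl$. We call it the \emph{type of the affine diagram}. The size $n$ of its axet is the \emph{period}.

\begin{lemma}\label{affine}
The type of $Y_{521}$ is $1\A$. The type of $Y_{222}$ is not $4\A$, $5\A$ or $6\A$.
\end{lemma}

\begin{proof}
For $u\in\Phi$, let $\bar x_u=\frac1n\sum_{k=0}^{n-1}x_{u+k\dl}$. We apply Lemma \ref{positive} to these vectors and the form $[\cdot,\cdot]$. Here $g_0$ is the mean from Table \ref{NStable}, while $g_1=13$ and $g_2=32$ by Corollary \ref{values}. So $g_0\geq32+19\theta$. This bound is $184$ for $E_8$ and $70$ for $E_6$.
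\end{proof}

\begin{corollary}\label{621}
There is no $Y_{621}$-system.
\end{corollary}

\begin{proof}
Let $u$ be the highest root of $Y_{421}$, so that $f_1=\dl-u$. Then $x_{f_1}=x_u$ by Lemma \ref{affine}. But the last node of the long arm is orthogonal to $u$ and adjacent to $f_1$. This contradicts Corollary \ref{values}.
\end{proof}

Type $4\B$ narrowly survives Lemma \ref{affine}. We remove it by splitting the Gram matrix in two.

\begin{lemma}\label{4B}
The type of $Y_{222}$ is not $4\B$.
\end{lemma}

\begin{proof}
Suppose that it is. Let $z$ be the axis of some root of $\Phi$ and set $\sg=\sg_z$. The roots of $\Phi$ orthogonal to this root form a system $\Psi$ of type $A_5$. Each $x_{u+k\dl}$ with $u\in\Psi$ forms a pair of type $2\A$ with $z$. The two forms
\[
[x,y]^\pm:=[x,y]\pm[x^\sg,y]=\tfrac12[x\pm x^\sg,y\pm y^\sg]
\]
on $A_+(z)$ are positive semidefinite. Applying Lemma \ref{positive} to the $\bar x_u$, $u\in\Psi$, gives $g_0^\pm+2g_1^\pm\geq3g_2^\pm$.

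By Lemma \ref{double}, $g_1^\pm=13\pm5$. For orthogonal $u,v\in\Psi$, let $\mu=[x_{u+k\dl}^\sg,x_{v+l\dl}]$. This is independent of $u,v,k,l$, because the affine Weyl group of $\Psi$ fixes $z$ and is transitive on such pairs of axes. So $g_2^\pm=32\pm\mu$. Moreover, $\mu=0$ or $\mu\geq32$, since the two axes defining $\mu$ commute.

It remains to bound $g_0^\pm$. The number $[x_u^\sg,x_{u+k\dl}]$ lies between $0$ and $256$, and it equals $32$ for $k=0$. For odd $k$, the two axes do not commute and so it is at most $13$. Therefore,
\[
g_0^-\leq74-\tfrac{32}4=66,\qquad g_0^+\leq74+\tfrac{32+13+256+13}4<153.
\]
If $\mu=0$, the minus sign gives $66+16\geq96$. If $\mu\geq32$, the plus sign gives $153+36\geq192$. Both are false.
\end{proof}

Period $2$ cannot be excluded within $Y_{222}$ itself. This is where we need all twelve nodes.

\begin{proposition}\label{period}
If $\Gamma$ contains $Y_{443}$, then $Y_{222}$ has period $3$.
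\end{proposition}

\begin{proof}
We may take $\Gamma=Y_{443}$, so $\dl=(11100;11100;1110)$. By Lemmas \ref{affine} and \ref{4B}, the period is at most $3$. Suppose that it is at most $2$. Let
\[
\rho=(11110;11110;0031).
\]
The root $\kappa=(10000;10000;0010)$ satisfies $\rho\cdot\kappa=a\cdot\kappa=1$. So $s_\kappa$ sends $\rho$ and $a$ to
\[
(01110;01110;0021)\quad\text{and}\quad(00000;00000;10\bar10).
\]
Permuting within the rows, we obtain $(11100;11100;0210)=b_3+\dl$ and $-b_3$. Hence $\rho$ is a root and, by our assumption on the period, $x_\rho$ commutes with $x_a$.

Next, $\rho$ is orthogonal to $b_1,c_1,d_1,b_2,c_2,b_3$, and $\rho\cdot e_1=\rho\cdot e_2=-1$. In particular, $\tau_{b_3}\tau_a$ fixes $x_\rho$. It sends $x_a$ to $x_{b_3}$, and so $[x_\rho,x_a]=[x_\rho,x_{b_3}]=32$. By Corollary \ref{values}, our axes now satisfy (\ref{gram}) for the tree with centre $a$ and arms
\[
(b_1,c_1,d_1,e_1,\rho,e_2),\qquad(b_2,c_2),\qquad(b_3).
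\]
This is a $Y_{621}$-system, contradicting Corollary \ref{621}.
\end{proof}

\section{Spider relation}

Here $\dl$ is the null vector of $Y_{222}$. Let $Q$ be the root lattice of $E_6=Y_{221}$ and $Q^*$ be its dual. The root lattice of $Y_{222}$ is $L_0=Q\oplus\ZZ\dl$. Recall \cite[Chapter 6]{Kac} that $W(Y_{222})$ is the semidirect product of $W(E_6)$ with the group of translations
\[
T_\nu\colon u\mapsto u+(u\cdot\dl)\nu-\left(u\cdot\nu+\tfrac12(\nu\cdot\nu)(u\cdot\dl)\right)\dl,\qquad\nu\in Q,
\]
and that $s_us_{u+k\dl}=T_{\pm ku}$ for $u\in\Phi$. Let $T=\{T_\nu:\nu\in3Q^*\}$. Equivalently, $T$ consists of the elements of $W(Y_{222})$ acting trivially on $L_0/3\ZZ\dl$. So its definition is symmetric in the three arms.

The following is known (see \cite[p.~232]{ATLAS}), but the calculation is short.

\begin{lemma}\label{S10}
Let $S=s_as_{b_1}s_{c_1}s_as_{b_2}s_{c_2}s_as_{b_3}s_{c_3}$. Then $S^{10}\in T$.
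\end{lemma}

\begin{proof}
Let $R$ be the isometry of $L_0$ which applies $s_a$, shifts the first row cyclically to the left, and then moves that row to the last place. It fixes $\dl$, and $R^3=S$ on $L_0$. The successive images of $-a$ under $R$ are
\[
\begin{gathered}
(100;100;001),\ (000;\bar101;000),\ (001;100;001),\ (100;001;010),\\
(001;010;001),\ (110;101;011),\ (101;011;101),\ (011;101;011),\\
(201;111;111),\ (011;011;011)=\dl-a.
\end{gathered}
\]
So $R^{10}$ adds $\dl$ to each of these vectors. The first six of them, together with $a$, are linearly independent, because each involves a new coordinate. As $L_0$ has rank $7$, it follows that $R^{10}-1$ maps $L_0$ into $\ZZ\dl$. Hence $R^{30}-1$ maps it into $3\ZZ\dl$.
\end{proof}

Period $3$ kills the translations by $3Q$, but this has index $3$ in $3Q^*$. The remaining factor is removed using the $27$ lines.

\begin{theorem}\label{spider}
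Suppose that $\Gamma$ contains $Y_{443}$ and $A$ is generated by a $\Gamma$-system. Then $S^{10}$ acts trivially on $A$.
\end{theorem}

\begin{proof}
By Proposition \ref{period}, $x_{u+3\dl}=x_u$ for $u\in\Phi$. So $T_\nu$ acts trivially on $A$ for all $\nu\in3Q$. Let $Z$ be the group induced by $T$ on $A$. It is a quotient of $3Q^*/3Q$, so it has order at most $3$ and it commutes with $W(E_6)$.

We show that $Z$ fixes every generator. It fixes the axes of $Y_{222}$, as the period is $3$. It also fixes the axes of the nodes orthogonal to $L_0$. This leaves the $d_i$ and, by symmetry, we need only consider $d_1$. We work inside $Y_{322}$.

Let $\Lambda$ be the orbit of $d_1$ under $W(E_6)$. It consists of the $27$ roots of $E_7=Y_{321}$ in which $d_1$ has coefficient $1$. Distinct $u,v\in\Lambda$ have $u\cdot v\in\{0,1\}$. The relation $u\cdot v=1$ defines the Schl\"afli graph, on which $W(E_6)$ has rank $3$. The orthogonal projections $u'$ of the $u\in\Lambda$ to $\RR Q$ lie in a single non-zero coset of $Q$ in $Q^*$, and $u'\cdot v'=u\cdot v-\frac23$. Also $u\cdot\dl=-1$, whence
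\[
u\cdot u^{T_\nu}=2-\tfrac12\nu\cdot\nu\qquad\text{and}\qquad u^{T_{u-v}}=v.
\]
Fix distinct $u,v\in\Lambda$. The two non-zero elements of $3Q^*/3Q$ are represented by $3v'$ and $-3u'$. They move $v$ to roots $\tilde v=u^{T_\nu}$, where $\nu=u'+2v'$ or $-2u'-v'$. In both cases $\nu\cdot\nu=4+4u\cdot v$, and so
\[
u\cdot\tilde v=-2u\cdot v.
\]
If $u\cdot v=0$, this gives $[x_u,x_{\tilde v}]=32$.

If $u\cdot v=1$, we claim that $[x_u,x_{\tilde v}]\leq13$. Here $u+\tilde v$ is isotropic and lies on the root string from $\tilde v$ to $\tilde v+2u$. Such an imaginary root is conjugate to a multiple of the null vector of an affine subdiagram \cite[Propositions 5.1 and 5.7]{Kac}. The only affine subdiagram of $Y_{322}$ is $Y_{222}$, so $(u+\tilde v)^w=k\dl$ for some $w\in W(Y_{322})$. As $(u+\tilde v)\cdot\dl=-2$, the integer $k$ divides $2$. Furthermore, $u^w\cdot\dl=0$, so $u^w$ does not involve $d_1$ and is a root of $Y_{222}$. Thus our pair of axes is conjugate to $x_{u^w},x_{u^w-k\dl}$. This has type $3\A$ or $3\C$, which proves the claim.

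Now apply Lemma \ref{positive} to the averages of the $x_u$, $u\in\Lambda$, over $Z$. We have shown that $g_1\leq13$ and $g_2=32$. Taking $\theta=4$, we get $g_0\geq108$. If $Z$ moved $x_{d_1}$, then Table \ref{NStable} would give $g_0\leq\frac13(256+32+32)<108$. So $Z=1$, and Lemma \ref{S10} completes the proof.
\end{proof}

\section{The Griess algebra}

We first list the known results that we need. For $p,q,r\geq2$, let $G_{pqr}$ be the quotient of $W(Y_{pqr})$ by the relation $S^{10}=1$.

\begin{enumerate}[label={\upshape (F\arabic*)}]
\item\label{FY} $G_{443}\cong2\times M$, the natural map $G_{443}\to G_{553}$ is an isomorphism, and $G_{444}\cong M\wr2$. In $G_{553}$, subdiagrams of shape $Y_{441}$, $Y_{432}$ and $Y_{333}$ generate subgroups with a composition factor $O_{10}^-(2)$, $Fi_{23}$ and ${}^2E_6(2)$, respectively \cite{ATLAS, CNS, IvanovGeom, Norton, IvanovY}.

\item\label{FV} $V$ is Euclidean and $\Aut(V)=M$. It has an identity $\1$ with $(\1,\1)=48$, and $V_0=\1^\perp$ is absolutely irreducible. Up to a scalar, $V_0$ has a unique invariant symmetric trilinear form, namely $(xy,z)$. The algebra is spanned by axes $\psi(t)$, indexed by the class $2A$ of $M$, with $\tau_{\psi(t)}=t$ and $\psi(t)^g=\psi(t^g)$. The type of the pair $\psi(s),\psi(t)$ is the name of the class of $st$ \cite{Griess, Conway, Tits, book}.

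\item\label{FM} The centraliser of $t\in2A$ is the perfect double cover $2{\cdot}B$ of the Baby Monster. The nine orbits of $M$ on pairs from $2A$ are determined by the class of the product. There are $|2{\cdot}B|/|Th|$ elements $s\in2A$ with $st\in3C$, and this is less than $|2A|/1000$. The smallest character degrees of $M$ are $1$, $196883$ and $21296876$. An element of order $2$ or $3$ whose centraliser has order divisible by $17$ lies in $2A$ or $3A$ \cite{ATLAS, GMS}.

\item\label{FB} A maximal subgroup of $B$ of order divisible by $17\cdot23$ is isomorphic to $Fi_{23}$ \cite{Wilson}.
\end{enumerate}

For a node $v$ of $Y_{553}$, let $t_v$ be the image of $s_v$ in $M$.

\begin{proposition}\label{exists}
The $t_v$ lie in $2A$ and the axes $\psi(t_v)$ form a $Y_{553}$-system.
\end{proposition}

\begin{proof}
The $t_v$ are conjugate and generate $M$, so they are involutions. If two of them were equal, then all would be, by Lemma \ref{pairs}. The nodes $e_1$ and $f_1$ are orthogonal to a subdiagram of shape $Y_{432}$, while $f_1$ and $f_2$ are orthogonal to $Y_{333}$. Both $Fi_{23}$ and ${}^2E_6(2)$ have order divisible by $17$. So $t_{f_1}$ and $t_{f_1}t_{f_2}$ lie in $2A$, and $t_{e_1}t_{f_1}$ lies in $3A$. Now (\ref{gram}) follows from Lemma \ref{pairs} and \ref{FV}.
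\end{proof}

Next we show that the Monster and its action on the axes determine the algebra. With the additional axioms of Majorana theory, this may well be familiar to specialists. We need it without them.

\begin{theorem}\label{rigid}
Suppose that $M\leq\Aut(A)$ and $A$ is generated by axes $x_t$, $t\in2A$, with $\tau_{x_t}=t$ and $x_t^g=x_{t^g}$ for $g\in M$. Then $x_t\mapsto\psi(t)$ extends to an isometric isomorphism $A\to V$.
\end{theorem}

\begin{proof}
We first show that each pair $x_s,x_t$ has the same type as $\psi(s),\psi(t)$. By \ref{FM}, it suffices to test one pair for each class of $st$. The axet has size $|st|$, which settles the classes $1A$, $5A$ and $6A$. The pairs inside an axet of type $6\A$ then settle $2A$ and $3A$.

The path formed by $a$ and the arms $1$ and $2$ of $Y_{443}$ gives a subgroup $S_{10}$ of $M$, whose transpositions and double transpositions lie in $2A$. Take $s=(25)(34)$, $s'=(13)(45)$ and $t=(67)$. Since $|ss'|=5$, Lemma \ref{double} shows that $(x_s,x_t)=0$. So this pair has type $2\B$, and $st$, which cannot lie in $2A$, lies in $2B$. The classes $4A$ and $4B$ follow, since the types $4\A$ and $4\B$ are distinguished by their pairs of commuting axes.

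It remains to exclude that the pairs with $st\in3C$ have type $3\A$. Let $P$ be the real permutation module on $2A$. All orbitals are symmetric, so $P$ is multiplicity-free. Hence $P=P_1\oplus P_2$, where $P_1\cong V$ and every constituent of $P_2$ has dimension at least $21296876$.

Let $k$ be the valency of the graph defined by $st\in3C$ and let $kN$ be its adjacency operator. Then $N$ has eigenvalue $1$ on the trivial constituent. On the constituent isomorphic to $V_0$ it is a scalar. So the average of $\psi(s)-\frac1{48}\1$ over the neighbours $s$ of $t$ is this scalar times $\psi(t)-\frac1{48}\1$. Taking the inner product with $\psi(t)$, we find that the scalar is
\[
\frac{\frac1{64}-\frac1{48}}{1-\frac1{48}}=-\frac1{188}.
\]
Since $\tr(N)=0$, the trace of $N$ on $P_2$ is $\frac{196883}{188}-1<1047$.

If our pairs had type $3\A$, the Gram matrix of the $x_t$ would be that of the $\psi(t)$ plus $\frac{9k}{256}N$. The Gram matrix of the $\psi(t)$ vanishes on $P_2$, so $N$ would be positive semidefinite there. Each of its eigenvalues on $P_2$ would then be at most $1047/21296876$, and we would have
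\[
1000<\frac{|2A|}k=\tr(N^2)<1+\frac{196883}{188^2}+\frac{1047^2}{21296876}<7.
\]
This contradiction shows that all types agree.

In particular, we may identify the span of the $x_t$ with $V$, as a Euclidean $M$-module. Let $F$ be the difference between the trilinear forms $(xy,z)$ induced on this space by the products of $A$ and of $V$. Put $\varepsilon(x)=(\1,x)$. By \ref{FV}, the invariant symmetric trilinear forms on $V$ form a $3$-dimensional space, and so
\[
\begin{aligned}
F(x,y,z)={}&\gm_1\varepsilon(x)\varepsilon(y)\varepsilon(z)\\
&+\gm_2\big(\varepsilon(x)(y,z)+\varepsilon(y)(x,z)+\varepsilon(z)(x,y)\big)+\gm_3(xy,z),
\end{aligned}
\]
where the last product is taken in $V$. For all axes $x=x_s$ and $y=x_t$ we have $F(x,x,y)=0$. This gives $\gm_1+\gm_2=0=2\gm_2+\gm_3$. If $x,y$ has type $2\B$, then $xy=0$ in both algebras. So $\gm_1+\gm_2(x+y,z)=0$ for any third axis $z$ of the family. As $(x+y,z)\leq\frac14$, we conclude that $F=0$.

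Thus, the orthogonal projection of $x_sx_t$ to $V$ is $\psi(s)\psi(t)$. These two vectors have the same length, since the length is determined by the type of the pair. Hence they are equal. So the span of the axes is closed under multiplication, and it is therefore all of $A$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
By Corollary \ref{values} and Theorem \ref{spider}, the group $G=G_{443}=\la\zeta\ra\times M$ acts on $A$. Its image is non-abelian, so the kernel lies in $\la\zeta\ra$. Let $H$ be the stabiliser of $x_{e_1}$ and let $s$ be the image of $s_{e_1}$ in $G$. Then $[H,s]\leq\la\zeta\ra\cap G'=1$. So
\[
H\leq C:=C_G(s)\cong2\times2{\cdot}B.
\]
The node $e_1$ is orthogonal to a subdiagram of shape $Y_{432}$, and the conjugate node $d_3$ is orthogonal to $Y_{441}$. By \ref{FY}, the image of $H$ in $C/Z(C)\cong B$ has order divisible by both $|Fi_{23}|$ and $|O_{10}^-(2)|$. The $2$-parts of these numbers are $2^{18}$ and $2^{20}$, so \ref{FB} shows that the image is all of $B$. Hence $H\geq C'=C\cap M$. Since $s\in H\setminus M$, we get $H=C$.

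It follows that $\zeta$ fixes $x_{e_1}$ and all its conjugates, and so it acts trivially on $A$. It also follows that the stabiliser of $x_{e_1}$ in $M$ is $C_M(t_{e_1})$. So the orbit of $x_{e_1}$ satisfies the hypothesis of Theorem \ref{rigid}. We obtain an isomorphism $A\to V$ sending each $x_v$ to $\psi(t_v)$.

Conversely, $V$ contains such a $12$-tuple by Proposition \ref{exists}. Any other one generates a subalgebra isomorphic to $V$, hence $V$ itself. So there is a unique automorphism of $V$ which takes it to $(\psi(t_v))$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{diagrams}$]
Existence is Proposition \ref{exists}. A diagram not contained in $Y_{553}$ contains $Y_{621}$ or $Y_{444}$, and the former is excluded by Corollary \ref{621}.

By Theorem \ref{spider}, $G_{444}\cong M\wr2$ would act on the algebra generated by a $Y_{444}$-system. The action would be faithful, as all proper quotients of this group are abelian. The generators lie outside $M\times M$, where all involutions are conjugate. But the products of two such involutions include all $(g,g^{-1})$, $g\in M$. Some of these have order greater than $6$, contrary to Theorem \ref{NS}.

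For the last claim, Lemma \ref{affine} shows that each $x_{f_i}$ is the axis of a root of $Y_{443}$. So Theorem \ref{main} applies.
\end{proof}

Let us note that Theorem \ref{spider} fails for both $Y_{442}$ and $Y_{433}$. The nodes of $Y_{441}$ generate $O_{10}^-(2){:}2$ in $M$, acting naturally on their root lattice modulo $2$ \cite{ATLAS}. This group has rank $3$ on the non-singular vectors. So the axes of two such vectors have type $2\A$ or $3\A$, according as the vectors are orthogonal or not. Setting $c_3=a+c_1+e_1+c_2+e_2$ gives a $Y_{442}$-system. Removing the node $e_2$ from it and adding $d_3=b_2+d_2+b_3$ gives a $Y_{433}$-system. In both, the period of $Y_{222}$ is $2$. As $S^{10}$ sends $a$ to $a-3\dl$, it acts non-trivially.

\section{Other parameters}

We now allow arbitrary $(\al,\bt)$. We need one consequence of the classification of symmetric $2$-generated algebras (see \cite{yabe}, \cite{guide} and \cite[Section 7]{forbidden}). If $\bt\neq\frac12$, then a real symmetric algebra with an axet of size $6$ is a quotient of one of the three algebras below. Here $\lm_k=(x_0,x_k)$. These numbers are the coefficients of the projections onto $x_0$, so they pass to quotients.
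\begin{enumerate}
\item $6\mathrm{Y}(\frac12,2)$, where $\lm_2=1$.
\item $6\mathrm{J}(2\bt,\bt)$, where $\lm_1=\lm_3=\frac\al2$ and $\lm_2=\frac\al4$.
\item $6\A(\al,\frac{\al^2}{4(1-2\al)})$, where $\al\neq\frac12$ and
\[
\lm_1=\frac{\al^2(2-3\al)}{16(1-2\al)^2},\qquad\lm_2=\frac{\al(21\al^2-18\al+4)}{16(1-2\al)^2},\qquad\lm_3=\frac\al2.
\]
\end{enumerate}

\begin{proof}[Proof of Theorem $\ref{parameters}$]
Suppose that $\al\geq\frac14$. Let $z=x_{e_2}$ and $\sg=\sg_z$, and consider the axes of the roots of $E_8=Y_{421}$. They all commute with $z$. Let $x,y$ be the axes of two roots with inner product $\pm1$, and let $x,x'$ be the axes of two orthogonal roots. Put
\[
\lm=(x,x')=(x,z)\neq0,1\qquad\text{and}\qquad\mu=(x^\sg,x').
\]
By Lemma \ref{double}, $\lla x^\sg,y\rra$ is symmetric with an axet of size $6$. In it, $\lm_1=(x^\sg,y)$, $\lm_2=(x,y)$ and $\lm_3=(x,x^\sg)$. None of these numbers depends on the chosen roots, since $W(E_8)$ fixes $z$. If $\al\neq\frac12$, then $\lm=\lm_3=\frac\al2$ and $\mu\in\{0,\frac\al2,1\}$.

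First let $\bt=\frac12$, which is the case of the split spin factors. The vector $x^\sg y-\bt(x^\sg+y)$ is fixed by $\tau_x$ and $\tau_y$, so it equals $y^\sg x-\bt(y^\sg+x)$. Taking the inner product with $x$ and using (\ref{3C}), we get
\[
\tfrac\al2(\lm_1+\lm_2-\tfrac\al2)-\lm_1=\tfrac12(\tfrac\al2+\lm_2-\lm_1-1).
\]
So $\lm_1+\lm_2=1+\frac\al2$, which means that $x+x^\sg=y+y^\sg$. By connectedness, also $x+x^\sg=x'+(x')^\sg$, and hence $\mu=1$. But then $x_{c_1}=x_a^\sg=x_{c_2}$, a contradiction.

So we are in one of the three cases above. Case (1) is impossible, as $x\neq y$. In the other two, let $\gm=\lm_2-\lm_1$. Lemma \ref{positive}, applied to the vectors $x-x^\sg$, gives
\begin{align}
1-\tfrac\al2+56\gm+63(\lm-\mu)&\geq0,\label{i1}\\
1-\tfrac\al2+8\gm-9(\lm-\mu)&\geq0,\label{i2}\\
1-\tfrac\al2-4\gm+3(\lm-\mu)&\geq0.\label{i3}
\end{align}
In case (2), $\gm=-\frac\al4$. Adding seven times (\ref{i2}) to (\ref{i1}) yields $\al\leq\frac14$. So $\al=\frac14$ and both inequalities are equalities. Then $\lm-\mu=\frac1{24}$, whereas $\lm=\frac18$ and $\mu\in\{0,\frac18,1\}$.

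In case (3), $\gm=\frac{\al(1-3\al)}{4(1-2\al)}$. Since $\lm-\mu\leq\frac\al2$, inequality (\ref{i3}) gives $\frac{(1-\al)^2}{1-2\al}\geq0$, and so $\al<\frac12$. Suppose that $\mu\geq\frac\al2$. Then (\ref{i1}) gives $\gm>-\frac1{56}$, which implies that $\al<\frac38$. Hence
\[
8(\lm_1+\lm_2)=\al\left(2+\frac{\al^2}{(1-2\al)^2}\right)\leq\frac{17\al}4.
\]
Lemma \ref{positive}, applied to the vectors $x+x^\sg$ with $\theta=8$, now gives
\[
0\leq1+\tfrac\al2+8(\lm_1+\lm_2)-9\al\leq1-\tfrac{17\al}4,
\]
which is false. Therefore $\mu=0$, and (\ref{i2}) becomes
\[
\frac{(1-\al)(1-4\al)}{1-2\al}\geq0.
\]
So $\al=\frac14$ and $\bt=\frac1{32}$. Corollary \ref{values} and Theorem \ref{main} finish the proof.
\end{proof}

Our inequalities do not exclude small values of $\al$, and our method depends on positivity throughout. This leaves two questions open.

\begin{question}
Is there a $Y_{443}$-system of type $(\al,\bt)$ with $\al<\frac14$? Does Theorem \ref{main} remain true if the Frobenius form is only assumed to be non-degenerate?
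\end{question}

\end{document}
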